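\documentclass[10pt,a4paper]{article}

\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage{cite}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\jr}{\langle r\rangle}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}

\begin{document}

\title{Breathers with prescribed $L^2$-norm for the planar Schr\"odinger-Poisson system}
\author{Claude}
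\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study the long-time behaviour of the attractive Schr\"odinger-Poisson system in the plane,
$$
i\psi_t-\Delta\psi+\gamma\bigl(\log|\cdot|*|\psi|^2\bigr)\psi=a|\psi|^{p-2}\psi,\qquad \gamma>0 .
$$
For $a=0$ and every value of the mass, we prove that each neighbourhood of the ground state in the energy space contains breathers, that is, solutions whose modulus is a nonconstant periodic function of time. They have the same mass as the ground state, and their periods form a set of Hausdorff dimension one. In particular the ground state is not asymptotically stable. When $a\ne0$ and $p$ is an even integer, the same holds near every nondegenerate radial standing wave. The logarithmic kernel traps all the harmonics of the solution, but it produces exponentially small divisors. We control them with weighted resolvent estimates and a lacunary choice of the frequency.
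\end{abstract}

\section{Introduction}

This paper is about the planar Schr\"odinger-Poisson system
$$
i\psi_t-\Delta\psi+\gamma w\psi=a|\psi|^{p-2}\psi,\qquad \Delta w=2\pi|\psi|^2\qquad\text{in }\R^2\times\R,
$$
with an attractive coupling $\gamma>0$, $a\in\R$ and $p>2$. Taking for $w$ the logarithmic potential of $|\psi|^2$ turns it into the single equation
\begin{equation}\label{SP}
i\psi_t-\Delta\psi+\gamma\bigl(\log|\cdot|*|\psi|^2\bigr)\psi=a|\psi|^{p-2}\psi .
\end{equation}
For $a=0$ this is the planar Schr\"odinger-Newton equation. The energy is finite on the space
$$
X=\Bigl\{u\in H^1(\R^2)\ :\ \|u\|_X^2:=\int_{\R^2}|\nabla u|^2+\bigl(1+\log(1+|x|)\bigr)|u|^2\,dx<\infty\Bigr\}
$$
of Stubbe \cite{St}. Masaki \cite{Ma} solved the Cauchy problem in $X$, globally in time when $a=0$.

A standing wave $\psi=e^{-i\lambda_0t}Q(x)$ of mass $c>0$ corresponds to a solution of
\begin{equation}\label{stat}
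-\Delta Q+\lambda_0Q+\gamma\bigl(\log|\cdot|*Q^2\bigr)Q=a|Q|^{p-2}Q,\qquad\int_{\R^2}Q^2\,dx=c .
\end{equation}
After the numerical study \cite{HMT}, much has been learned about these solutions. For $a=0$ there is exactly one positive radial solution of each mass \cite{CSV,St}, which we call the \emph{ground state}. Every positive solution is a translate of it \cite{CW}, and its nondegeneracy was studied in \cite{BCV}. Sign-changing solutions were found in \cite{SV,CW,DW}. Cingolani and Jeanjean \cite{CJ} treated the problem with prescribed mass for general $a$ and $p$. They obtained global minimizers of the energy (for $a=0$, the ground states), local minimizers and infinitely many radial solutions. They also observed that the compactness of minimizing sequences points to orbital stability.

Behind these results lies the question of whether standing waves describe the long-time behaviour of \eqref{SP}. For a dispersive equation on the whole space the expected answer is yes. A small oscillation around a stable standing wave should lose its energy by radiation, because its higher harmonics fall into the continuous spectrum \cite{Si,SW}. We show that for \eqref{SP} the answer is no.

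\begin{definition}
A \emph{breather} is a solution $\psi\in C(\R,X)$ of \eqref{SP} such that $e^{i\lambda t}\psi(t)$ is periodic in $t$ for some $\lambda\in\R$, and $|\psi(t)|$ is not constant in $t$. Its \emph{period} is the minimal period of $|\psi(t)|$.
\end{definition}

Our first result concerns the Schr\"odinger-Newton equation and holds for all values of its parameters.

\begin{thm}\label{main}
Let $\gamma>0$, $a=0$, $c>0$, and let $Q$ be the ground state of mass $c$. For every $\varepsilon>0$, equation \eqref{SP} has radial breathers $\psi$ such that
\begin{equation}\label{close}
\int_{\R^2}|\psi(t)|^2\,dx=c\quad\text{and}\quad\|e^{i\lambda t}\psi(t)-Q\|_X<\varepsilon\qquad\text{for all }t\in\R .
\end{equation}
The periods of these breathers form a set of Hausdorff dimension one.
\end{thm}

The orbit of a breather is relatively compact in $X$, so it emits no radiation. It does not settle down to a standing wave either.

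\begin{cor}\label{nostab}
Let $\gamma>0$ and $a=0$. No ground state $Q$ is asymptotically stable. More precisely, every neighbourhood of $Q$ in $X$ contains an initial datum, of the same mass, whose solution has the following property: there is no path $x(t)$ for which $|\psi(\cdot+x(t),t)|$ converges in $L^2_{loc}(\R^2)$ to a nonzero limit as $t\to+\infty$.
\end{cor}

The construction uses neither the sign of $Q$ nor its minimality. It needs only the following property.

\begin{definition}\label{nondeg}
A real radial solution $Q\in X$ of \eqref{stat} is \emph{nondegenerate} if $(v,h)=(0,0)$ is the only pair, with $v\in X$ real and radial and $h\in\R$, such that $\int Qv=0$ and
$$
-\Delta v+\lambda_0v+\gamma(\log|\cdot|*Q^2)v+2\gamma\bigl(\log|\cdot|*(Qv)\bigr)Q-a(p-1)|Q|^{p-2}v+hQ=0 .
$$
\end{definition}

\begin{thm}\label{general}
Let $\gamma>0$, $a\in\R$, and let $p\ge4$ be an even integer. The conclusion of Theorem \ref{main} holds for every nondegenerate radial solution $Q$ of \eqref{stat}. The breathers can be taken real analytic in $t$ with values in $H^2(\R^2)\cap X$, and such that $\sup_t\int|x|\,|\psi(t)|^2dx<\infty$.
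\end{thm}

\begin{cor}\label{small}
Let $\gamma>0$, $a\in\R$, and let $p\ge4$ be an even integer. For every sufficiently small $c>0$, equation \eqref{SP} has breathers of mass $c$, whose periods form a set of Hausdorff dimension one.
\end{cor}

Breathers on the whole space are rare. The classical examples come from complete integrability \cite{SY}, or from the invariant family of Gaussians of the logarithmic Schr\"odinger equation \cite{BM,Fe}. Other constructions use a specially chosen periodic medium \cite{BCLS} or an external trap \cite{GT}, or give solutions of infinite energy \cite{Sc}. Equation \eqref{SP} is translation invariant and we use no explicit formula. To our knowledge no breather was known for it.

We now describe the mechanism, for $\gamma=c=1$. We look for $\psi=e^{-i\lambda t}\sum_ku_k(|x|)e^{ik\omega t}$. The harmonic $u_k$ has energy $E_k=k\omega-\lambda$ and moves in a potential that behaves like $\log|x|$. For $k\ge1$ it cannot escape, but it fills a disc of radius $e^{E_k}$, and the radial eigenvalues near $E_k$ are only about $e^{-E_k}$ apart. The divisors are thus exponentially small in $k$ for every $\omega$, whereas the usual schemes \cite{CrW,GT} rely on polynomial lower bounds. Three facts get around this.

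First, if $E_k$ keeps a distance of order $e^{-E_k}$ from the spectrum, then the resolvent is bounded between weighted spaces uniformly in $k$ (Lemma \ref{resolvent}). Second, at fixed mass the nonlinear change of the potential decays at infinity. A norm that ties the index $k$ to the decay in space then makes the problem a contraction (Lemma \ref{aux}). Third, the scales $e^{-E_k}$ are lacunary, so a single parameter is enough to make all the harmonics nonresonant.

That parameter is the amplitude $A$ of one highly excited mode, of radius $R$. Exciting it changes $\lambda$ by about $-A^2\log R$ and changes $E_1$ much less (Lemma \ref{twist}). In the range $R^{-2}\ll A^2\ll R^{-1}$ this shift is large enough to detune the second harmonic, while the problem remains perturbative. For this reason no arithmetic assumption on the spectrum is needed.

Several ingredients are borrowed. Replacing a Nash-Moser iteration by a contraction, on a thin set of strongly nonresonant frequencies, is an idea of Bambusi \cite{Ba}. Scheider \cite{Sc} built radial breathers by inverting a Helmholtz operator in weighted spaces for each harmonic. The nested intervals of Subsection \ref{final} follow the argument of Pollington \cite{Po} and de Mathan \cite{dM} for lacunary sequences. The linear estimates rest on the Liouville-Green transformation \cite{Ol}.

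We do not know whether the set of periods has positive measure, whether the breathers are stable, or whether they exist when $a\neq0$ and $p$ is not an even integer.

Section \ref{prelim} contains the linear estimates. Theorem \ref{general} is proved in Section \ref{construction}: Subsection \ref{reduction} reduces the problem to two scalar equations, Subsection \ref{scalar} studies them, and Subsection \ref{final} solves them. In Section \ref{ground} we deduce Theorem \ref{main} and the two corollaries.

\begin{notation}
In Sections \ref{prelim} and \ref{construction} all functions of $x$ are radial, and may be complex valued. We write $r=|x|$, $\jr=(1+r^2)^{1/2}$, $(f,g)=\int_{\R^2}fg$ without conjugation, and
$$
\|f\|_t=\|\jr^tf\|_{L^2(\R^2)},\qquad|f|_t=\|f\|_t+\|\jr^tf\|_{L^\infty}\qquad(t\in\R).
$$
Thus $\|\cdot\|_0$ is the $L^2$-norm. The constant $C$ and the constants implied by $\lesssim$ may depend on $Q$, $a$, $p$ and on the exponents of the weights, and on nothing else.
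\end{notation}

\section{Preliminary results}\label{prelim}

Put $\beta=(\gamma c)^{1/2}$ and $\psi(x,t)=c^{1/2}\beta\,e^{-it\beta^2\log\beta}\,\tilde\psi(\beta x,\beta^2t)$. This substitution changes the coupling and the mass to $1$, preserves nondegeneracy, and replaces $a$ by
\begin{equation}\label{scaling}
a\,\gamma^{(p-4)/2}c^{p-3}.
\end{equation}
From now on $\gamma=c=1$ and $p=2q+2$, with $q\ge1$ an integer. We fix a real radial solution $Q\in X$ of \eqref{stat} and set
$$
V=\log|\cdot|*Q^2-aQ^{2q},\qquad H=-\Delta+V .
$$
For radial $\rho$, Newton's theorem gives
\begin{equation}\label{newton}
(\log|\cdot|*\rho)(r)=\int_{\R^2}\log\max(r,|y|)\,\rho(y)\,dy .
\end{equation}
By elliptic regularity and the radial lemma, $Q$ is smooth and tends to $0$ at infinity. Hence $V$ is smooth and $V-\log r\to0$. On radial functions $H$ is self-adjoint, bounded below and has compact resolvent. Moreover $HQ=-\lambda_0Q$.

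\begin{lem}\label{elliptic}
Let $U$ be locally bounded, with $U\ge M\ge1$. Then, for every $t\in\R$,
$$
\|(-\Delta+U)^{-1}f\|_t\lesssim M^{-1}\|f\|_t,\qquad\|\jr^t(-\Delta+U)^{-1}f\|_{L^\infty}\lesssim M^{-1/2}\|f\|_t .
$$
\end{lem}

\begin{proof}
By the maximum principle $|(-\Delta+U)^{-1}f|\le\Gamma(\sqrt M\,\cdot)*|f|$, where $\Gamma$ is the kernel of $(-\Delta+1)^{-1}$. The function $\jr^{|t|}\Gamma(\sqrt M\,\cdot)$ has $L^1$-norm $O(M^{-1})$ and $L^2$-norm $O(M^{-1/2})$. We conclude by Young's inequality and $\langle x\rangle^t\lesssim\langle y\rangle^t\langle x-y\rangle^{|t|}$.
\end{proof}

Let $u\in D(H)$ solve $(H-E)u=f$. If $\Theta$ is bounded and $V-E+\Theta\ge1$, then
\begin{equation}\label{shift}
u=(H-E+\Theta)^{-1}(f+\Theta u).
\end{equation}
For fixed $E$ we may take $\Theta$ compactly supported. So eigenfunctions of $H$, and $Q$ among them, decay faster than any power of $r$. Integrating the radial equation from infinity shows that their derivatives do too. By \eqref{newton} the same is true of $V-\log r$ and of $V'-1/r$.

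Next we introduce the operators
$$
W\rho=\log|\cdot|*\Bigl(\rho-Q^2\int\rho\Bigr),\qquad\cK b=W(Qb)-aqQ^{2q-1}b,\qquad Bb=Q\,\cK b .
$$
Observe that $W(Q^2)=0$.

\begin{lem}\label{Wlem}
For $t>0$ and $\sigma\ge0$,
$$
\|\jr^tW\rho\|_{L^\infty}\lesssim\|\jr^t\rho\|_{L^1\cap L^2},\qquad\|\jr^t\cK b\|_{L^\infty}\lesssim|b|_{-\sigma},\qquad\|Bb\|_t\lesssim\|b\|_{-\sigma}.
$$
\end{lem}

\begin{proof}
The function $\rho_0=\rho-Q^2\int\rho$ has zero integral. By \eqref{newton}, $W\rho(r)=\int_{|y|>r}\log(|y|/r)\rho_0\,dy$, and we use $\log z\lesssim z^t$ when $r\ge1$. When $r\le1$, \eqref{newton} gives $|W\rho(r)|\le\int|\log|y||\,|\rho_0|\,dy$. This proves the first bound. The other two follow from the decay of $Q$.
\end{proof}

\begin{lem}\label{bordered}
If $Q$ is nondegenerate, the operator
$$
\cM:D(H)\times\C\to L^2\times\C,\qquad\cM(v,h)=\bigl((H+\lambda_0+2B)v+hQ,\ (Q,v)\bigr),
$$
is invertible. If $\cM(v,h)=(f,z)$ and $t\ge0$, then $|v|_t+|h|\lesssim\|f\|_t+|z|$.
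\end{lem}

\begin{proof}
Since $B$ is bounded and $H$ has compact resolvent, $\cM$ is Fredholm of index $0$. When $(Q,v)=0$ we have $W(Qv)=\log|\cdot|*(Qv)$, so Definition \ref{nondeg} says that $\cM$ is injective. Hence $\|v\|_0+|h|\lesssim\|f\|_0+|z|$. Now apply \eqref{shift} with $E=-\lambda_0$, together with Lemmas \ref{elliptic} and \ref{Wlem}.
\end{proof}

The rest of this section is devoted to high energies. Let $E$ be large, $R=e^E$, and let $u\in D(H)$ solve $(H-E)u=f$. The function $y=r^{1/2}u$ satisfies
\begin{equation}\label{ode}
y''+\Bigl(E-V+\frac1{4r^2}\Bigr)y=-r^{1/2}f .
\end{equation}
Put $r_0=E^{-1/2}$, $I=[r_0,R/3]$ and $m(r)=E-\log r$. Then $1\le m\le2E$ on $I$, and $m\ge E/2$ for $r\le\sqrt R$. Splitting $I$ at $\sqrt R$ we get, for $\sigma>1/2$,
\begin{equation}\label{mint}
\int_Im^{-1/2}r^{-2}\,dr\lesssim1,\qquad\int_Im^{-1/2}\jr^{-2\sigma}\,dr\lesssim E^{-1/2}.
\end{equation}
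The Liouville-Green variables $Y=m^{1/4}y$ and $Z=m^{-1/2}Y'$ solve
$$
Y'=m^{1/2}Z,\qquad Z'=-m^{1/2}Y+\Psi Y-m^{-1/4}r^{1/2}f,
$$
where
$$
\Psi=m^{-1/2}\Bigl(V-\log r-\frac1{4r^2}+\frac{m''}{4m}-\frac{5m'^2}{16m^2}\Bigr)=O(m^{-1/2}r^{-2}).
$$
The amplitude $\cA=(|Y|^2+|Z|^2)^{1/2}$ therefore satisfies $|\cA'|\le|\Psi|\cA+m^{-1/4}r^{1/2}|f|$. By \eqref{mint} and Gronwall's lemma,
\begin{equation}\label{amp}
\sup_I\cA\lesssim\inf_I\cA+\int_Im^{-1/4}r^{1/2}|f|\,dr .
\end{equation}
On the disc $\{r<r_0\}$ we have $|E-V|\le2E$, while the first Dirichlet eigenvalue of $-\Delta$ exceeds $5E$. Applying this to $u-u(r_0)$ gives
\begin{equation}\label{inner}
\|u\|_{L^2(r<r_0)}\lesssim E^{-1/2}|u(r_0)|+E^{-1}\|f\|_0 .
\end{equation}

\begin{lem}\label{propagation}
Let $\sigma>1/2$ and let $E$ be large. If $u\in D(H)$ and $(H-E)u=f_1+f_2$, then
$$
\|u\|_{-\sigma}\lesssim E^{-1/4}\Lambda,\qquad\text{where}\quad\Lambda=E^{-1/4}\|f_1\|_\sigma+R^{1/2}\|f_2\|_0+R^{-1/2}\|u\|_0 .
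$$
\end{lem}

\begin{proof}
On $\{R/12<r<R\}$ the function $V-E$ is bounded independently of $E$. Caccioppoli's inequality gives $\int_{R/6}^{R/3}\cA^2dr\lesssim\|u\|_0^2+\|f_1+f_2\|_0^2$, so $\inf_I\cA\lesssim\Lambda$. By the Cauchy-Schwarz inequality and \eqref{mint}, the integral in \eqref{amp} is also $O(\Lambda)$. Hence $\cA\lesssim\Lambda$ on $I$.

Since $|y|\le m^{-1/4}\cA$, \eqref{mint} gives the required bound on $I$. We also get $|u(r_0)|\lesssim\Lambda$, so \eqref{inner} gives it for $r<r_0$. The region $r>R/3$ contributes $O(R^{-\sigma}\|u\|_0)$, and $R^{-\sigma}\lesssim E^{-1/4}R^{-1/2}$.
\end{proof}

\begin{lem}\label{gap}
There exist $\delta\in(0,1)$ and $E_*>0$ such that, for all $z\ge E_*$, the interval $[z,z+10\delta e^{-z}]$ contains at most one eigenvalue of $H$.
\end{lem}

\begin{proof}
Radial eigenvalues are simple. Let $E$ and $E+d$ be two of them, with $E$ large and $0<d\le1/R$. It suffices to bound $Rd$ from below by a positive constant. Choose a real combination $u$ of the two eigenfunctions with $\|u\|_0=1$ and $u(r_0)=0$. Then $f=(H-E)u$ satisfies $\|f\|_0\le d$.

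By \eqref{inner}, $\|u\|_{L^2(r<r_0)}\lesssim d/E$. Integrating $\Delta u$ over this disc gives $|u'(r_0)|\lesssim d$, so $\cA(r_0)\lesssim d$. By \eqref{amp}, $\cA\lesssim R^{1/2}d$ on $I$, and therefore
$$
\int_{r<R/3}u^2\,dx\lesssim(Rd)^2 .
$$
Let $U=E-V+1/(4r^2)$. Then $-U'\ge1/(2r)$ for $r\ge R/3$, and \eqref{ode} gives $(y'^2+Uy^2)'=U'y^2-2r^{1/2}fy'$. Each normalized eigenfunction $\varphi$ satisfies the virial identity $2\|\nabla\varphi\|_0^2=\int rV'\varphi^2\lesssim1$. Hence $y'$ is bounded in $L^2(R/3,\infty)$. Integrating over $(R/3,\infty)$ we find $\int_{R/3}^\infty y^2r^{-1}dr\lesssim Rd^2+d$, and so
$$
\int_{R/3<r<6R}u^2\,dx\lesssim(Rd)^2+Rd .
$$
Finally $V\ge E+d+1$ for $r\ge3R$. Let $\chi$ vanish for $r\le3R$ and equal $1$ for $r\ge6R$, with $|\nabla\chi|\lesssim1/R$. Testing the equation of either eigenfunction $\varphi$ with $\chi^2\varphi$ gives $\int\chi^2\varphi^2\le\int|\nabla\chi|^2\varphi^2\lesssim R^{-2}$. Adding the three regions, $1\lesssim(Rd)^2+Rd+R^{-2}$.
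\end{proof}

We define the set of nonresonant energies by
$$
\Omega=\{E\ge E_*\ :\ \operatorname{dist}(E,\operatorname{spec}H)\ge\delta e^{-E}\}.
$$
We use the notation $G(E)$ in three situations.
\begin{itemize}
\item[(a)] If $E\in\Omega$, then $G(E)=(H-E)^{-1}$.
\item[(b)] If $|E-L|\le\delta e^{-L}$, where $L$ is a large eigenvalue with real normalized eigenfunction $\varphi$, then $G(E)$ is the inverse of $H-E$ on $\varphi^\perp$, extended by $G(E)\varphi=0$.
\item[(c)] If $E$ is large and negative, then $G(E)=(H-E)^{-1}$.
\end{itemize}
In case (c), Lemma \ref{elliptic} gives, for all $t\in\R$,
\begin{equation}\label{negative}
\|G(E)f\|_t\lesssim|E|^{-1}\|f\|_t,\qquad|G(E)f|_t\lesssim\|f\|_t .
\end{equation}

\begin{lem}\label{resolvent}
Let $\sigma>1/2$ and $t\ge0$. In cases {\rm(a)} and {\rm(b)}, for $E$ large, the operator $G=G(E)$ satisfies
\begin{gather}
\|Gf\|_{-\sigma}\lesssim E^{-1/4}R^{1/2}\|f\|_0,\qquad\|Gf\|_0\lesssim E^{-1/4}R^{1/2}\|f\|_\sigma,\label{G1}\\
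\|Gf\|_{-\sigma}\lesssim E^{-1/2}\|f\|_\sigma,\label{G2}\\
|Gf|_{-\sigma}\lesssim\|f\|_\sigma,\qquad|Gf|_t\lesssim\|f\|_t+ER^{t+1/2}\|f\|_\sigma .\label{G3}
\end{gather}
In case {\rm(b)} we also have
\begin{equation}\label{phi}
\|\varphi\|_{-\sigma}\lesssim L^{-1/4}R^{-1/2},\qquad|\varphi|_{-\sigma}\lesssim L^{1/4}R^{-1/2},\qquad|\varphi|_t\lesssim LR^t .
\end{equation}
\end{lem}

\begin{proof}
Let $(H-E)u=f$. Apply \eqref{shift} and Lemma \ref{elliptic}, first with $\Theta=2E$ and then with $\Theta=2E\,1_{\{r<3R\}}$. This gives
\begin{equation}\label{two}
\|\jr^{-\sigma}u\|_{L^\infty}\lesssim E^{-1/2}\|f\|_{-\sigma}+E^{1/2}\|u\|_{-\sigma},\qquad|u|_t\lesssim\|f\|_t+ER^t\|u\|_0 .
\end{equation}
Lemma \ref{propagation} and \eqref{two}, applied to $\varphi$ at the energy $L$, give \eqref{phi}.

In both cases $\|Gf\|_0\lesssim R\|f\|_0$, by the definition of $\Omega$ or by Lemma \ref{gap}. Lemma \ref{propagation} with $f_1=0$ yields the first bound in \eqref{G1}. The second follows by duality, since $G$ is self-adjoint.

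Now $(H-E)Gf=f+f_2$, where $f_2=0$ in case (a) and $f_2=-(f,\varphi)\varphi$ in case (b). By \eqref{phi}, $|(f,\varphi)|\lesssim E^{-1/4}R^{-1/2}\|f\|_\sigma$. So Lemma \ref{propagation} with $f_1=f$, together with \eqref{G1}, gives \eqref{G2}. Finally \eqref{G3} follows from \eqref{two}, \eqref{G1}, \eqref{G2} and \eqref{phi}.
\end{proof}

\section{The case of a nondegenerate standing wave}\label{construction}

In this section $Q$ is nondegenerate. We let $L$ be a large eigenvalue of $H$, with real normalized eigenfunction $\varphi$, and we put $R=e^L$. The symbol $o(\cdot)$ refers to $L\to\infty$ and is uniform in all the other parameters.

\subsection{Reduction to two scalar equations}\label{reduction}

We identify a sequence $u=(u_k)_{k\in\Z}$ of radial functions with the series $\sum u_ke^{ik\theta}$, so that products are convolutions in $k$. A function of $r$ is a sequence supported at $k=0$. The operators $W$, $\cK$ and $B$ act on each harmonic. We set $(u^*)_k=u_{-k}$. The map $u\mapsto u^*$ is complex linear, and $uu^*=|u|^2$ when all the $u_k$ are real. For $u=Q+v$ define
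$$
F(v)=\Bigl[W(uu^*)-a\bigl((uu^*)^q-Q^{2q}\bigr)\Bigr]u,\qquad S(v)=\frac12\sum_k(v_k,v_k).
$$
We shall solve
\begin{equation}\label{system}
(H-E_k)u_k+F_k(v)=0\quad(k\in\Z),\qquad(Q,v_0)+S(v)=0,
\end{equation}
where $E_k=k\omega-\lambda$. The last equation means that $\sum_k(u_k,u_k)=1$.

The bracket in the definition of $F$ equals $\cK(v+v^*)+P(v)$, where $P(v)=W(vv^*)+P_{loc}(v)$. Here $P_{loc}$ is a polynomial in $Q,v,v^*$ whose monomials have degree at least $2$ in $(v,v^*)$. Thus
$$
F(v)=B(v+v^*)+N(v),\qquad N(v)=N^\flat(v)+P(v)v,\qquad N^\flat(v)=v\,\cK(v+v^*)+QP(v).
$$

As parameters we use $\xi=(E,\mu)$, where $E=E_1$ and $\lambda=\lambda_0+\mu$. Then
$$
\omega=E+\lambda_0+\mu,\qquad E_k=kE+(k-1)(\lambda_0+\mu).
$$
The admissible set is
$$
\cD=\{\xi\ :\ |E-L|\le\delta/R,\quad|\mu|\le1/R,\quad E_k\in\Omega\ \text{ for all }k\ge2\}.
$$
The first two conditions imply
\begin{equation}\label{Ek}
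L/2\le E_k/k\le2L\quad(k\ne0),\qquad e^{E_k}\le(CR)^k\quad(k\ge1).
\end{equation}
For $\xi\in\cD$ and $k\ne0$ we put $G_k=G(E_k)$. This is case (a) for $k\ge2$, case (b) for $k=1$ and case (c) for $k\le-1$.

We now fix
$$
\nu=\frac1{100},\qquad s=\frac12+\nu,\qquad\tau=\frac32+5\nu,\qquad\kappa=R^{1+3\nu}.
$$
The Banach spaces of solutions, sources and potentials are defined by the norms
\begin{gather*}
\|v\|_\cX=\sum_k\bigl(\kappa^k|v_k|_{-s}+\kappa^{-k}|v_k|_\tau\bigr),\qquad
\|f\|_\cY=\sum_k\bigl(\kappa^k\|f_k\|_s+\kappa^{-k}\|f_k\|_\tau\bigr),\\
\|U\|_\cZ=\sum_l\kappa^{|l|}\|\jr^{2s}U_l\|_{L^\infty}.
\end{gather*}
The weight $w_k=\kappa^k\jr^{-s}+\kappa^{-k}\jr^\tau$ that appears in $\cX$ satisfies
\begin{equation}\label{weights}
w_{k+l}\,w_k\ge\kappa^{|l|}\jr^{2s},\qquad w_k\ge\jr^{s+\nu},\qquad w_k\ge R^{s|k|}\jr^\nu .
\end{equation}
The first two bounds hold because $\tau-s=2(s+\nu)$. The third is clear for $k<0$. For $k\ge0$ it follows from $x+y\ge x^{1-\vartheta}y^\vartheta$ with $\vartheta=(s+\nu)/(s+\tau)$, because $\kappa^{1-2\vartheta}=R^s$. We also record that
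\begin{equation}\label{decayk}
\sum_k\kappa^{|k|}|v_k|_{-s}\le\|v\|_\cX,\qquad\sum_k\kappa^{|k|}\|f_k\|_s\le\|f\|_\cY .
\end{equation}

\begin{lem}\label{products}
The map $F:\cX\to\cY$ is a polynomial whose homogeneous parts are bounded independently of $L$. If $\|v\|_\cX,\|v'\|_\cX\le\eta\le1$, then
\begin{align}
\|N(v)-N(v')\|_\cY+|S(v)-S(v')|&\lesssim\eta\,\|v-v'\|_\cX,\label{strong}\\
\sum_k\|N_k(v)-N_k(v')\|_s+|S(v)-S(v')|&\lesssim\eta\sum_k\|v_k-v_k'\|_{-s}.\label{weak}
\end{align}
\end{lem}

\begin{proof}
Since $(uv^*)_l=\sum_ku_{k+l}v_k$, the first bound in \eqref{weights} gives
$$
\sum_l\kappa^{|l|}\|\jr^{2s}(uv^*)_l\|_{L^1\cap L^\infty}\lesssim\|u\|_\cX\|v\|_\cX .
$$
By Lemma \ref{Wlem}, $\|uv^*\|_\cZ+\|W(uv^*)\|_\cZ\lesssim\|u\|_\cX\|v\|_\cX$. Moreover $\cZ$ is a Banach algebra, $\|Uu\|_\cY\le\|U\|_\cZ\|u\|_\cX$ and $\|Q\|_\cX\lesssim1$. This proves the first statement and \eqref{strong}.

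For \eqref{weak}, expand $N(v)-N(v')$ into multilinear terms. Each contains exactly one factor $d=v-v'$ or $d^*$, at least two other factors, and at least one factor coming from $v$ or $v'$. By \eqref{weights}, $\sum_k|v_k|_{s+\nu}+\sum_k|v'_k|_{s+\nu}\lesssim\eta$. It remains to apply, harmonic by harmonic, the following consequences of Lemma \ref{Wlem}:
$$
\|W(df_1)f_2\|_s+\|W(f_1f_2)d\|_s+\|f_1f_2d\|_s\lesssim\|d\|_{-s}|f_1|_{s+\nu}|f_2|_{s+\nu}.
$$
Any further factors in the local terms are bounded in $L^\infty$. The bound on $S$ is the Cauchy-Schwarz inequality.
\end{proof}

For $\xi\in\cD$ and $A\in\C$ consider the auxiliary system, with unknowns $v\in\cX$ and $h\in\C$,
\begin{equation}\label{auxsys}
\left\{
\begin{aligned}
&v_k=\delta_{k1}A\varphi-G_kF_k(v)\qquad(k\ne0),\\
&\cM(v_0,h)=-\bigl(N_0(v)+hv_0,\ S(v)\bigr),
\end{aligned}
\right.
\end{equation}
where $\delta_{k1}$ is the Kronecker symbol. Its linearization involves the operators $(G_k+G_{-k})B$. By \eqref{negative}, \eqref{G2} and Lemma \ref{Wlem},
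\begin{equation}\label{smallB}
\|G_kf\|_{-s}\lesssim L^{-1/2}\|f\|_s,\qquad\|G_kBb\|_{-s}\lesssim L^{-1/2}\|b\|_{-s}\qquad(k\ne0).
\end{equation}
So $I+(G_k+G_{-k})B$ has a uniformly bounded inverse for the norm $\|\cdot\|_{-s}$. We define the real sequence $\Phi$, supported at $k=\pm1$, by
\begin{equation}\label{Phi}
b=\bigl(I+(G_1+G_{-1})B\bigr)^{-1}\varphi,\qquad\Phi_1=\varphi-G_1Bb,\qquad\Phi_{-1}=-G_{-1}Bb .
\end{equation}
Then $\Phi_1+\Phi_{-1}=b$. By \eqref{phi} and Lemma \ref{Wlem}, for each $t\ge0$,
\begin{equation}\label{Bb}
\|Bb\|_t\lesssim\|b\|_{-s}\lesssim L^{-1/4}R^{-1/2}.
\end{equation}

\begin{lem}\label{aux}
Let $L$ be large, $\xi\in\cD$ and $|A|\le R^{-3/4}$. Put $\eta=|A|R^{1/2+4\nu}$, so that $\eta\le R^{-1/5}$. Then \eqref{auxsys} has a solution $(v,h)$ with $v=A\Phi+\tilde v$ and
$$
\|A\Phi\|_\cX\lesssim\eta,\qquad\|\tilde v\|_\cX+|h|\lesssim\eta^2 .
$$
It is holomorphic in $A$, and real for real $A$.
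\end{lem}

\begin{proof}
We first claim that $f\mapsto(G_kf_k)_{k\ne0}$ is bounded from $\cY$ to $\cX$, uniformly in $L$. For $k\le-1$ this is \eqref{negative}. For $k\ge1$ it follows from \eqref{G3}, because \eqref{Ek} gives, for large $L$,
$$
E_k\,e^{(\tau+1/2)E_k}\le2kL\,(CR)^{(2+5\nu)k}\le\kappa^{2k}.
$$
Given $f\in\cY$, consider next the linear system
$$
z_k=-G_k\bigl(f_k+B(z_k+z_{-k})\bigr)\qquad(k\ne0).
$$
For $k\ge1$ the sum $b_k=z_k+z_{-k}$ must solve
\begin{equation}\label{pair}
\bigl(I+(G_k+G_{-k})B\bigr)b_k=-G_kf_k-G_{-k}f_{-k}.
\end{equation}
This determines $b_k$, and $\sum_{k\ge1}\kappa^k\|b_k\|_{-s}\lesssim\|f\|_\cY$ by \eqref{decayk}. By Lemma \ref{Wlem}, the sequence $(Bb_{|k|})_{k\neq0}$ has $\cY$-norm $O(\|f\|_\cY)$. So the system has a unique solution $z=Tf$, and $\|Tf\|_\cX\lesssim\|f\|_\cY$.

In the same way, \eqref{phi} and \eqref{Bb} give
$$
\|\Phi\|_\cX\lesssim\kappa|\varphi|_{-s}+\kappa^{-1}|\varphi|_\tau+\kappa\|Bb\|_\tau\lesssim R^{1/2+4\nu}.
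$$
With $v=A\Phi+\tilde v$, system \eqref{auxsys} becomes
$$
\tilde v_k=(TN(v))_k\quad(k\ne0),\qquad(\tilde v_0,h)=-\cM^{-1}\bigl(N_0(v)+h\tilde v_0,\ S(v)\bigr).
$$
By \eqref{strong} and Lemma \ref{bordered} with $t=\tau$, the right-hand side is a contraction on a ball of radius $C\eta^2$ in $\cX\times\C$. The iterates starting from $0$ are polynomials in $A$, real for real $A$, and they converge uniformly.
\end{proof}

We write $h=h(A,\xi)$ and, for $A\ne0$, we set
$$
g(A,\xi)=A^{-1}\bigl(\varphi,F_1(v)\bigr).
$$
By \eqref{auxsys}, $(H-E)v_1+F_1(v)=A(L-E+g)\varphi$ and $(H+\lambda_0+h)u_0+F_0(v)=0$. Therefore $v$ solves \eqref{system} as soon as
\begin{equation}\label{bif}
\xi=(E,\mu)\in\cD,\qquad E=L+g(A,\xi),\qquad\mu=h(A,\xi).
\end{equation}

\subsection{Properties of $g$ and $h$}\label{scalar}

The next lemma shows that the amplitude moves $\mu$ much more than it moves $E$.

\begin{lem}\label{twist}
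For $\xi\in\cD$ and $0<|A|\le R^{-3/4}$,
$$
h(A,\xi)=-LA^2+o(L)|A|^2,\qquad g(A,\xi)=g_0(\xi)+o(L)|A|^2,
$$
where $g_0(\xi)=(\varphi,Bb)=o(1/R)$.
\end{lem}

\begin{proof}
The bound on $g_0$ follows from \eqref{phi} and \eqref{Bb}.

\smallskip\noindent
\emph{Step 1: the size of the harmonics.} Put $n(v)=\sum_k|v_k|_\nu$ and $\|U\|_*=\sum_l\|U_l\|_{L^\infty}$. If $n(v),n(v')\le1$, Lemma \ref{Wlem} gives
\begin{equation}\label{nest}
\begin{gathered}
\|P(v)-P(v')\|_*\lesssim\bigl(n(v)+n(v')\bigr)n(v-v'),\\
\sum_k\|N_k^\flat(v)\|_s\lesssim n(v)^2,\qquad\sum_k\|(P(v)v)_k\|_\nu\lesssim n(v)^3 .
\end{gathered}
\end{equation}
We use the third bound in \eqref{weights}. It shows that $n(v)\lesssim\eta$, and that the harmonics $k\ne0$ contribute $O(R^{-s}\eta)=O(|A|R^{3\nu})$ to $n(v)$. Lemma \ref{bordered} with $t=\nu$ gives $|v_0|_\nu+|h|\lesssim n(v)^2+|h|\,|v_0|_\nu$. Since $n(v)$ and $h$ are small, it follows that
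\begin{equation}\label{v0}
|v_0|_\nu+|h|\lesssim|A|^2R^{6\nu}.
\end{equation}
The harmonics $|k|\ge2$ belong to $\tilde v$ and contribute $O(R^{-2s}\eta^2)=O(|A|^2R^{6\nu})$. The harmonics $\tilde v_{\pm1}$ contribute $O(R^{-s}\eta^2)=O(|A|R^{-1/6})$. Let $\hat v$ denote $v$ with the harmonics $\pm1$ removed. We have shown that
\begin{equation}\label{sizes}
n(v)+n(A\Phi)\lesssim|A|R^{3\nu},\qquad n(\hat v)\lesssim|A|^2R^{6\nu},\qquad n(\tilde v)\lesssim|A|R^{-1/6}.
\end{equation}

\noindent
\emph{Step 2: the linear profile.} From \eqref{Phi}, \eqref{Bb}, \eqref{negative} and Lemma \ref{resolvent} we obtain, for each $\sigma>1/2$,
\begin{equation}\label{Phiest}
\|\Phi_1-\varphi\|_0\lesssim L^{-1/2},\quad|\Phi_1|_{-\sigma}\lesssim L^{1/4}R^{-1/2},\quad\|\Phi_1\|_2\lesssim LR^2,\quad|\Phi_{-1}|_\nu\lesssim R^{-1/2}.
\end{equation}
As $(H-E)\Phi_1$ is bounded in $L^2$, we have $\|\nabla\Phi_1\|_0^2\lesssim L$. The radial lemma then gives $r\Phi_1(r)^2\lesssim L^{1/2}$. Using this for $r\ge\sqrt R$, and \eqref{Phiest} with $\sigma=s$ for $r\le\sqrt R$, we find $\|\Phi_1\|_{L^\infty}=o(1)$.

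Let $\ell=\log\jr$. We claim that
\begin{equation}\label{conc}
\|(\ell-L)\Phi_1\|_0=o(L).
\end{equation}
Fix $\varepsilon\in(0,1)$ and choose $\sigma>1/2$ with $(1-\varepsilon)\sigma<1/2$. By \eqref{Phiest}, the region $\jr\le R^{1-\varepsilon}$ contributes $O(L^{5/4}R^{(1-\varepsilon)\sigma-1/2})=o(1)$. In the region $\jr\ge R^{1+\varepsilon}$ we have $|\ell-L|\le R^{-\varepsilon}(\jr/R)^2$, so it contributes $O(LR^{-\varepsilon})$. The remaining region contributes at most $2\varepsilon L$. This proves \eqref{conc}.

Now put $\cU=W(\Phi_1^2)$. We have $\log|\cdot|*Q^2=\ell+O(1)$. Also, $\log\max(r,|y|)$ differs from $\max(\ell(r),\ell(y))$ by $O(1+|\log|y||\,1_{\{|y|<1\}})$. So \eqref{newton} and \eqref{conc} give, uniformly in $r$,
$$
\cU(r)=\int\bigl(\ell(y)-\ell(r)\bigr)_+\Phi_1(y)^2\,dy+O(1)=\bigl(L-\ell(r)\bigr)_++o(L).
$$
Consequently
\begin{equation}\label{Uest}
\|\cU\|_{L^\infty}\lesssim L,\qquad\|(\cU-L)Q\|_0=o(L),\qquad\|\cU\Phi_1\|_0=o(L).
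\end{equation}
The terms of $W(\Phi\Phi^*)$ that contain $\Phi_{-1}$ are $O(R^{3\nu-1/2})$ in the norm $\|\cdot\|_*$. Since $\|\Phi\|_*=o(1)$, we also have $\|P_{loc}(A\Phi)\|_*=o(|A|^2)$. Together with \eqref{nest} and \eqref{sizes}, this yields
\begin{equation}\label{Pexp}
\|P(v)-A^2\cU\|_*=o(|A|^2).
\end{equation}
Note also that, by \eqref{sizes} and \eqref{Phiest},
\begin{equation}\label{vsmall}
\sum_k\|v_k\|_0\lesssim|A|,\qquad\sum_k|v_k|_{-s}=o(|A|).
\end{equation}

\noindent
\emph{Step 3: the function $h$.} By \eqref{auxsys},
$$
\cM(v_0,h+LA^2)=-\bigl(N_0(v)-LA^2Q+hv_0,\ S(v)\bigr).
$$
By \eqref{Uest} and \eqref{Pexp}, $\|QP_0(v)-LA^2Q\|_0=o(L)|A|^2$. The other terms on the right are $v\,\cK(v+v^*)$, $P(v)v$, $hv_0$ and $S(v)$. They are $O(|A|^2)$, by Lemma \ref{Wlem}, \eqref{nest}, \eqref{v0}, \eqref{sizes} and \eqref{vsmall}. Lemma \ref{bordered} now gives $h+LA^2=o(L)|A|^2$.

\smallskip\noindent
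\emph{Step 4: the function $g$.} A quadratic expression in $v_1$ and $v_{-1}$ has only even harmonics. Hence
$$
\|N^\flat_{\pm1}(v)\|_s\lesssim n(v)n(\hat v)+n(v)^3\lesssim|A|^3R^{9\nu}.
$$
By \eqref{Pexp}, \eqref{vsmall}, \eqref{Uest}, \eqref{Phiest} and \eqref{sizes},
$$
\|(P(v)v)_{\pm1}\|_0\lesssim|A|^3\|\cU\Phi_1\|_0+L|A|^2\bigl(|A|\,\|\Phi_{-1}\|_0+n(\tilde v)\bigr)+o(|A|^3)=o(L)|A|^3 .
$$
The function $\tilde b=\tilde v_1+\tilde v_{-1}$ solves \eqref{pair} with $k=1$ and $f=N(v)$. We use \eqref{smallB} for the part $N^\flat(v)$, and \eqref{G1} and \eqref{negative} for the part $P(v)v$. This gives $\|\tilde b\|_{-s}=o(L)R^{1/2}|A|^3$. Finally
$$
A(g-g_0)=(\varphi,B\tilde b)+\bigl(\varphi,N_1^\flat(v)\bigr)+\bigl(\varphi,(P(v)v)_1\bigr).
$$
Since $\|\varphi\|_{-s}\lesssim R^{-1/2}$ and $\|\varphi\|_0=1$, each term is $o(L)|A|^3$.
\end{proof}

The resolvents are not Lipschitz in $\xi$ as operators from $\cY$ to $\cX$. We therefore compare two solutions in a weaker norm.

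\begin{lem}\label{lipschitz}
For $\xi,\xi'\in\cD$ and $0<|A|\le R^{-3/4}$,
$$
|g(A,\xi)-g(A,\xi')|+|h(A,\xi)-h(A,\xi')|\lesssim L^{-1/2}|\xi-\xi'| .
$$
\end{lem}

\begin{proof}
Primes refer to $\xi'$. Put $d=v-v'$ and
$$
D=|h-h'|+\|d_0\|_0+\sum_{k\ne0}\|d_k\|_{-s}.
$$
For $k\ne0$,
$$
d_k=-G_k\bigl[B(d_k+d_{-k})+N_k(v)-N_k(v')\bigr]-(G_k-G_k')F_k(v').
$$
The resolvent identity $G_k-G_k'=(E_k-E_k')G_kG_k'$, together with \eqref{G1}, \eqref{negative} and \eqref{Ek}, gives
$$
\|(G_k-G_k')f\|_{-s}\lesssim L^{-1/2}|k|(CR)^{|k|}\,|\xi-\xi'|\,\|f\|_s .
$$
Now $F(v')$ is the sum of $ABb'$, placed in the harmonics $\pm1$, and of a term of $\cY$-norm $O(\eta^2)$. Since $CR/\kappa\le1/2$, \eqref{Bb} and \eqref{decayk} give
$$
\sum_{k\ne0}|k|(CR)^{|k|}\|F_k(v')\|_s\lesssim|A|R^{1/2}+R\kappa^{-1}\eta^2\lesssim|A|R^{1/2}.
$$
For $k=0$, Lemma \ref{bordered} and \eqref{weak} give $|h-h'|+\|d_0\|_0\lesssim\eta D$. Summing over $k$, and using \eqref{smallB} and \eqref{weak}, we obtain
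$$
D\lesssim(L^{-1/2}+\eta)D+L^{-1/2}|A|R^{1/2}|\xi-\xi'| .
$$
Hence $D\lesssim L^{-1/2}|A|R^{1/2}|\xi-\xi'|$. As $|A|R^{1/2}\le1$, this proves the bound on $h$. For $g$ we have
$$
|g-g'|\le|A|^{-1}\|\varphi\|_{-s}\|F_1(v)-F_1(v')\|_s\lesssim|A|^{-1}R^{-1/2}D . \qedhere
$$
\end{proof}

\subsection{Proof of Theorem \ref{general}.}\label{final}

\emph{Step 1: a Lipschitz curve of parameters.} Put $x_*=LR^{-3/2}/4$. For $0<A\le R^{-3/4}/2$ we use the variable $x=LA^2\in(0,x_*]$ and write
$$
h(A,\xi)=-x+\alpha(x,\xi),\qquad g(A,\xi)=\beta(x,\xi).
$$
The functions $h+LA^2$ and $g-g_0$ are holomorphic in $A$, the singularity of $g$ at $0$ being removable. By Lemma \ref{twist} and Cauchy's estimate on the disc of centre $A$ and radius $A$, their derivatives are $o(L)A$. Hence $\partial_x\alpha$ and $\partial_x\beta$ are $o(1)$. Together with Lemma \ref{lipschitz}, this shows that the real functions $\alpha$ and $\beta$ have Lipschitz constants $o(1)$ on $(0,x_*]\times\cD$. Lemma \ref{twist} also gives
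$$
\sup|\alpha|=o(x_*),\qquad\sup|\beta|=o(1/R).
$$
By McShane's extension theorem and a truncation, we extend $\alpha$ and $\beta$ to $\R^3$ with the same bounds. (We do not yet know that $\cD$ is nonempty. If it were empty we would take $\alpha=\beta=0$.)

Let $J=[-2x_*/3,-x_*/3]$. For $\mu\in J$ the system
$$
x=-\mu+\alpha(x,E,\mu),\qquad E=L+\beta(x,E,\mu)
$$
has a unique solution $(x(\mu),E(\mu))$, by the contraction principle. For large $L$ we have $x(\mu)\in(0,x_*]$, $|E(\mu)-L|\le\delta/R$ and $|\mu|\le1/R$, and $E(\cdot)$ is $\frac14$-Lipschitz. So \eqref{bif} holds, with $A=(x(\mu)/L)^{1/2}$, for every $\mu$ in the set
$$
\Sigma=\{\mu\in J\ :\ E_k(\mu)\in\Omega\ \text{ for all }k\ge2\},\qquad E_k(\mu)=kE(\mu)+(k-1)(\lambda_0+\mu).
$$
For $k\ge2$, the difference quotients of $E_k(\cdot)$ lie in $[k/4,2k]$. The map $\mu\mapsto\omega=E(\mu)+\lambda_0+\mu$ is bi-Lipschitz.

\smallskip\noindent
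\emph{Step 2: the set $\Sigma$ is large.} Call an interval \emph{good} if it has the form $[z,z+\delta e^{-z}]$ and lies in $\Omega$. For $z\ge E_*$, the interval $[z,z+10\delta e^{-z}]$ contains a good interval starting at $z+\delta e^{-z}$ or at $z+8\delta e^{-z}$. Indeed, by Lemma \ref{gap}, one of the intervals $[z,z+3\delta e^{-z}]$ and $[z+7\delta e^{-z},z+10\delta e^{-z}]$ contains no eigenvalue.

We say that a subinterval of $J$ has \emph{order} $k$ if $E_k(\cdot)$ maps it onto a good interval. The length of $E_2(J)$ is at least $x_*/6$, which is much larger than $R^{-2}$, while $e^{-E_2}\lesssim R^{-2}$. So $J$ contains an interval of order $2$.

Let $k\ge3$ and let $J'$ have order $k-1$, with $E_{k-1}(J')=[z,z+\delta e^{-z}]$. Then
$$
|E_k(J')|\ge\frac k4\,|J'|\ge\frac k4\cdot\frac{\delta e^{-z}}{2(k-1)}\ge\frac{\delta e^{-z}}8 .
$$
The left endpoint of $E_k(J')$ is $z'=z+\omega$, where $e^\omega\ge R/C$. So $E_k(J')$ contains at least $R/C$ consecutive blocks of length $10\delta e^{-z'}$, and we pick a good interval in each block as above. Their preimages are intervals of order $k$ inside $J'$. By \eqref{Ek} they are separated by gaps of length at least $(CR)^{-k}$.

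The intersection of these nested families is a Cantor set contained in $\Sigma$. We now use the following standard bound \cite[Example 4.6]{Fa}. If each interval of generation $k-1$ contains at least $m_k\ge2$ intervals of generation $k$, separated by gaps of length at least $\varepsilon_k$, with $\varepsilon_k$ decreasing, then the limit set has Hausdorff dimension at least $\liminf_k\log(m_1\cdots m_{k-1})/\log(1/(m_k\varepsilon_k))$. We obtain
\begin{equation}\label{dim}
\dim_H\Sigma\ge\frac{\log(R/C)}{\log(CR)}=1-o(1).
\end{equation}

\noindent
\emph{Step 3: the solutions.} Fix $\mu\in\Sigma$, let $u=Q+v$ be the corresponding real solution of \eqref{system}, and set
$$
\psi(x,t)=e^{-i\lambda t}\sum_ku_k(x)e^{ik\omega t}.
$$
By \eqref{weights} and \eqref{decayk}, $|v_k|_\nu\lesssim R^{-s|k|}\eta$ and $\|F_k(v)\|_0\lesssim\kappa^{-|k|}\eta$. We have $Hv_k=E_kv_k-F_k(v)-\delta_{k0}\mu Q$ and $|V|\lesssim\jr^\nu$. With \eqref{Ek} this gives
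$$
\sum_k2^{|k|}\bigl(\|v_k\|_{H^2}+\|v_k\|_X\bigr)\lesssim\eta+|\mu|=o(1).
$$
So $\psi$ is real analytic in $t$ with values in $H^2\cap X$, and $\sup_t\|e^{i\lambda t}\psi(t)-Q\|_X=o(1)$. The second bound in \eqref{weights} gives $\sup_t\int|x|\,|\psi(t)|^2dx<\infty$.

System \eqref{system} says that
$$
i\psi_t+H\psi+\Bigl[W(|\psi|^2)-a\bigl(|\psi|^{2q}-Q^{2q}\bigr)\Bigr]\psi=0 .
$$
The bracket is real and bounded, so $\|\psi(t)\|_0^2$ is constant. Its time average is $\sum_k\|u_k\|_0^2=1$. Hence $\|\psi(t)\|_0=1$ for all $t$, and $W(|\psi|^2)=\log|\cdot|*|\psi|^2-\log|\cdot|*Q^2$. This shows that $\psi$ solves \eqref{SP}.

\smallskip\noindent
\emph{Step 4: the modulus is not constant.} Suppose that $|\psi|^2=\rho(r)$ does not depend on $t$. Then $U=\log|\cdot|*\rho-a\rho^q$ does not depend on $t$ either, and $(-\Delta+U-E_k)u_k=0$ for each $k$. The function $u_0$ is close to $Q$, and $(u_1,\varphi)=A>0$. So $u_0$ and $u_1$ are nontrivial solutions of linear ordinary differential equations, and neither vanishes on an interval.

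On the other hand, the continuity equation and radial symmetry give $\operatorname{Im}(\bar\psi\,\partial_r\psi)=0$. On an interval where $\rho>0$, the phase of $\psi$ therefore depends only on $t$. There $u_0$ and $u_1$ are both nonzero multiples of $\sqrt\rho$. This forces $E_0=E_1$, that is $\omega=0$, which is false. Thus $\psi$ is a breather.

\smallskip
Given $\varepsilon>0$, the breathers constructed from all sufficiently large eigenvalues $L$ satisfy \eqref{close}. By \eqref{dim}, the corresponding numbers $2\pi/\omega$ form a set of Hausdorff dimension one. Each of them is an integer multiple of the period of its breather. By the countable stability of the Hausdorff dimension, the set of periods has dimension one as well. \qed

\section{The case of the ground state}\label{ground}

We keep the normalization $\gamma=c=1$. The next lemma is a version at fixed mass of the radial nondegeneracy result of \cite{BCV}. We include the short proof, which follows the argument of Lenzmann \cite{Le}.

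\begin{lem}\label{gs}
If $a=0$, the ground state $Q$ is nondegenerate.
\end{lem}

\begin{proof}
For $\beta>0$, the function $\beta^2Q(\beta x)$ solves the equation in \eqref{stat} with $\lambda_0$ replaced by $\beta^2(\lambda_0+\log\beta)$. Differentiating at $\beta=1$, we find that $Z=2Q+rQ'$ satisfies
$$
(H+\lambda_0)Z+2\bigl(\log|\cdot|*(QZ)\bigr)Q+(2\lambda_0+1)Q=0,\qquad(Q,Z)=1 .
$$
Let $(v,h)$ solve the linear problem in Definition \ref{nondeg}. Then $v$ is smooth, and we can choose $t\in\R$ so that $z=v-tZ$ vanishes at the origin. We have $(H+\lambda_0)z+DQ=0$, where $D$ differs from $2\log|\cdot|*(Qz)$ by a constant. Hence
$$
\bigl(rQ^2(z/Q)'\bigr)'=rQ^2D,\qquad(rD')'=4\pi rQz,\qquad z(0)=z'(0)=D'(0)=0 .
$$
Suppose $D(0)\ne0$. After a change of sign, $D(0)>0$. The two equations show that $z/Q$ and $D$ increase as long as $D>0$, and hence on all of $(0,\infty)$. So $r(Qz'-Q'z)$ is positive and increasing. This is impossible, because it is integrable on $(0,\infty)$.

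Therefore $D(0)=0$, and $z\equiv0$ by uniqueness for this linear Cauchy problem. Then $v=tZ$, and $(Q,v)=0$ gives $t=0$. Thus $v=0$ and $h=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{gs}, Theorem \ref{general} applies with $a=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nostab}]
Let $\psi$ be a breather given by Theorem \ref{main}, with period $T$. Suppose that $|\psi(\cdot+x(t),t)|\to w\ne0$ in $L^2_{loc}$. Fix $t_0$. Along the times $t_0+nT$, translates of the fixed function $|\psi(t_0)|\in L^2$ converge to $w$. Since $w\ne0$, the translations stay bounded, and $w$ is a translate of $|\psi(t_0)|$.

So the functions $|\psi(t_0)|$, $t_0\in\R$, are all translates of one another. They are radial, and a nonzero $L^2$ function has at most one centre of radial symmetry. Hence they coincide, which contradicts the definition of a breather.
\end{proof}

\begin{proof}[Proof of Corollary \ref{small}]
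Since $p>3$, the coefficient \eqref{scaling} tends to $0$ with $c$. So it suffices to find a nondegenerate radial solution of \eqref{stat} for $\gamma=c=1$ and small $|a|$. Let $X_r$ be the space of real radial functions in $X$, and consider the $C^1$ map
$$
(u,\lambda,a)\mapsto\Bigl(-\Delta u+\lambda u+(\log|\cdot|*u^2)u-au^{p-1},\ \int u^2-1\Bigr)
$$
from $X_r\times\R\times\R$ to $X_r^*\times\R$. At the ground state, with $a=0$, its derivative in $(u,\lambda)$ is Fredholm of index $0$. Indeed $H+C:X_r\to X_r^*$ is an isomorphism for large $C$, and $X_r$ embeds compactly in $L^2$. By Lemma \ref{gs} this derivative is injective, hence invertible.

The implicit function theorem gives a radial solution for each small $|a|$. The derivative remains invertible there, so this solution is nondegenerate, and Theorem \ref{general} applies.
\end{proof}

\end{document}
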